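\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\m}{{\mathbf m}}
\newcommand{\zero}{{\mathbf 0}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{defin}{\medskip\noindent{\it Definition:\/} }{\medskip}
\numberwithin{equation}{section}

\title[Wehrl entropy on matrix balls]{Wehrl entropy and contractive inclusions of Bergman spaces on matrix balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Wehrl problem for a holomorphic discrete series asks whether the coherent states maximize all $L^{2p}$ norms of the coherent state transform, and hence minimize its entropy. The answer is known in rank one, and in higher rank for integer $p$.

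We give a positive answer on the ball of $r\times n$ matrices, $2\le r\le n$, for every real $p>1$ and every real weight $\nu\ge r(2r+1)$, and we show that there are no other extremals. The bound on $\nu$ does not involve $n$. When $n>2r^2$ the theorem therefore covers the entire scalar holomorphic discrete series of the universal cover of $SU(r,n)$. In each rank, this solves the problem on all but finitely many matrix balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the sharp $L^p$ theory of the weighted Bergman spaces of the matrix ball
\[
D=D_{r,n}=\{z\in\C^{r\times n}: zz^*<1\},\qquad r\le n,
\]
which is the Hermitian symmetric space of $SU(r,n)$ and has rank $r$. Put $h(z,w)=\det(1-zw^*)$. For real $\nu>n+r-1$, the measure
\begin{equation}\label{SIGMA}
d\sigma_\nu=c_\nu\,h(z,z)^{\nu-n-r}dz,\qquad
c_\nu=\pi^{-rn}\prod_{i=1}^r\prod_{j=1}^n(\nu-i-j+1),
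\end{equation}
has mass one \cite{H}. The holomorphic functions in $L^2(\sigma_\nu)$ form a Hilbert space $H_\nu$, and these spaces make up the scalar holomorphic discrete series of the universal cover of $SU(r,n)$. The {\it Wehrl problem} for this series is to decide whether
\begin{equation}\label{MAIN}
\int_D|f|^{2p}\,d\sigma_{p\nu}\ \le\ \|f\|_\nu^{2p}\qquad(f\in H_\nu,\ p>1).
\end{equation}
Reproducing kernels give equality. Differentiating at $p=1$, one finds that (\ref{MAIN}) would make them the states of least classical entropy.

The problem goes back to Wehrl's conjecture \cite{W} for the Heisenberg group, which was proved by Lieb \cite{L}. Lieb and Solovej treated $SU(2)$ and the symmetric representations of $SU(N)$ \cite{LS1,LS2}, and posed the problem for $SU(1,1)$ \cite{LS3}. Kulikov \cite{Ku} solved that case by means of the isoperimetric inequality of the hyperbolic plane; see also Frank \cite{F}. For the unit ball of $\C^n$ the problem was reduced to the isoperimetric conjecture in complex hyperbolic space (see \cite[\S 5]{NRT}), and Kalaj has recently given a solution along these lines \cite{Ka}.

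This method is tied to rank one, since for $r\ge2$ the level sets of a coherent state are not geodesic spheres. The closest earlier result in higher rank that we know is due to van Haastrecht and Zhang \cite{HZ}. They prove the sharp inequality for all holomorphic discrete series, vector-valued ones included, when $p$ is an integer. The scalar case for integer $p$ comes from the product inequality for reproducing kernels (cf.\ \cite{A,Bu}). These arguments use tensor powers, so they do not reach real exponents or the entropy. We obtain both, for real weights and in every rank.

\subsection{Background}

Let $\m=(m_1\ge\dots\ge m_r\ge0)$ denote a partition. For a box $\square$ of its diagram in row $i$ and column $j$, put $c(\square)=j-i$, and let $(\nu)_\m=\prod_{\square\in\m}(\nu+c(\square))$. Under $U(r)\times U(n)$ the polynomials on $\C^{r\times n}$ split into inequivalent irreducible spaces $\pcal_\m$. We write $f=\sum f_\m$ for the corresponding expansion. For every $\nu>r-1$, define $H_\nu$ by the norm
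\begin{equation}\label{NORM}
\|f\|_\nu^2=\sum_\m\frac{\|f_\m\|_F^2}{(\nu)_\m},
\end{equation}
where $\|\cdot\|_F$ is the Fischer norm, $\|z^\gamma\|_F^2=\gamma!$. We use the following theorem of Hua \cite{H} and Faraut--Kor\'anyi \cite{FK}.

\begin{itemize}
\item $H_\nu$ is a space of holomorphic functions on $D$ with reproducing kernel $h(z,w)^{-\nu}$.
\item For $\nu>n+r-1$, (\ref{NORM}) is the norm of $L^2(\sigma_\nu)$.
\item The same holds for $\nu=n$, if $\sigma_n$ denotes the invariant probability measure on the Shilov boundary $\{\zeta:\zeta\zeta^*=1\}$.
\end{itemize}

The {\it coherent states} are the unit vectors $k_w^\nu$, $w\in D$, and their unimodular multiples, where $k_w(z)=h(w,w)^{1/2}/h(z,w)$. If $\nu>n+r-1$ and $\|f\|_\nu=1$, the {\it Wehrl entropy} of $f$ is
\[
\scal(f)=-c_\nu\int_D u\log u\ \frac{dz}{h(z,z)^{n+r}},\qquad
u(z)=|\langle f,k_z^\nu\rangle_\nu|^2=|f(z)|^2h(z,z)^\nu .
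\]

\subsection{Statement of results}

\begin{theo}\label{THEO}
Let $2\le r\le n$, and let $\nu$ and $p$ be real numbers with
\[
\nu\ge r(2r+1),\qquad p>1,\qquad p\nu>n+r-1 .
\]
Then (\ref{MAIN}) holds for all $f\in H_\nu$. Equality holds if and only if $f$ is a multiple of a coherent state.
\end{theo}

\begin{cor}\label{ENT}
Let $2\le r\le n$, $\nu>n+r-1$ and $\nu\ge r(2r+1)$. Then every unit vector $f\in H_\nu$ satisfies
\[
\scal(f)\ \ge\ \sum_{i=1}^r\sum_{j=1}^n\frac{\nu}{\nu-i-j+1},
\]
with equality if and only if $f$ is a coherent state.
\end{cor}

If $n>2r^2$, then $\nu>n+r-1$ implies $\nu>r(2r+1)$. {\it On these domains the Wehrl problem is thus solved completely:} for all exponents, and for all real weights down to the bottom of the discrete series. For $n\le 2r^2$ we fall short of the full range, since the weights $n+r-1<\nu<r(2r+1)$ are not covered.

\subsection{Outline of the proof}

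Write $|z|^2=\tr zz^*$ and $\mu=p\nu$. We follow the strategy which Frank and Lieb \cite{FL} used on the Heisenberg group. An extremal function is moved by an automorphism until its barycenter is $0$, and its second variation is tested in the directions $z_{ij}f$. For a unit vector $f$ this yields
\begin{equation}\label{HESS0}
p\,\frac{\int|z|^2|f|^{2p}d\sigma_\mu}{\int|f|^{2p}d\sigma_\mu}\ \le\ \sum_{i,j}\|z_{ij}f\|_\nu^2 .
\end{equation}
Constants give equality, and we must show that no other extremal satisfies (\ref{HESS0}). On the Shilov boundary this is easy, because there $|z|^2=r$. In the interior we need an upper bound for the integral of $|f|^{2p}$ against
\[
\Theta=r-|z|^2=\tr(1-zz^*),
\]
and the bound has to become an identity at $p=1$.

We obtain it in two steps. First we add columns to $z$. This changes neither side of (\ref{MAIN}), and it lets us assume that $r-1<\mu-n\le r$. Second, we write $z=y^{1/2}\zeta$ with $y=zz^*$, and apply the boundary inequality to $\zeta\mapsto f(y^{1/2}\zeta)$ for each $y$. What remains is an integral over the eigenvalues of $y$, which we estimate by a correlation inequality.

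\subsection{Heuristic proof}

The following count is not used later, but it explains the threshold. After the columns have been added, the eigenvalues of $y$ lie within about $r/\nu$ of $1$, so $\Theta$ is about $r^2/\nu$. Let $p$ be close to $1$. Each box of $\m$ pushes (\ref{HESS0}) towards failure by about $(p-1)/\nu$. The boundary inequality is not exact, and costs a relative error of about $(p-1)r^2/\nu^2$ per box. This error is multiplied by $\Theta$. The gain should therefore exceed the loss once $\nu^2$ is a large multiple of $r^4$.

\subsection{Outline of the rigorous proof}

For $\nu>r$ define
\begin{equation}\label{TAU}
\tau_\nu(\m)=1-\prod_{j=1}^r\Big(1-\frac1{x_j}\Big),\qquad x_j=\nu+m_j-j+1,
\end{equation}
and
\[
\ell_\nu(\m)=-\log\frac{\nu\,\tau_\nu(\m)}r,\qquad
\kappa_\nu(\m)=r-(\nu-n)\tau_\nu(\m).
\]
We will see that $\kappa_\nu(\m)$ is the value of the right side of (\ref{HESS0}) on unit vectors of $\pcal_\m$. We write $\zero$ for the empty partition and $(1)$ for the partition with one box.

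\begin{defin}
The triple $(n,\mu,p)$ is {\it admissible} if $p>1$, $\mu>r\lceil p\rceil$, and either $\mu=n$ or $\mu>n+r-1$. We then put $\nu=\mu/p$, so that $\nu>r$, and $J(f)=\int|f|^{2p}d\sigma_\mu$. A probability vector $(\rho_\m)$ {\it dominates} $f\in H_\nu$ if $\|f_\m\|_\nu^2\le\rho_\m$ for all $\m$. The triple satisfies the {\it moment condition} if there is $c>0$ such that
\begin{equation}\label{MC}
\frac p{J(f)}\int|z|^2|f|^{2p}d\sigma_\mu\ \ge\ \sum_\m\rho_\m\kappa_\nu(\m)+c\,(1-\rho_\zero)
\end{equation}
whenever $\rho$ dominates $f$ and $J(f)\ge1$.
\end{defin}

Theorem \ref{THEO} rests on two lemmas.

\begin{lem}[Reduction]\label{RED}
If an admissible triple satisfies the moment condition, then $J(f)\le\|f\|_\nu^{2p}$ on $H_\nu$. If moreover $\mu>n+r-1$, then equality holds only for multiples of coherent states.
\end{lem}

\begin{lem}[Moment estimate]\label{MOM}
Let $r\ge2$, $p>1$, $\nu\ge n$ and $\nu\ge r(2r+1)$. Suppose that $\mu=p\nu=n+s$ with $r-1<s\le r$. If $\rho$ dominates $f\in H_\nu$, then
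\[
p\int\Theta\,|f|^{2p}d\sigma_\mu\ \le\ pr-\sum_\m\rho_\m\kappa_\nu(\m)-c_*(1-\rho_\zero),
\]
where $c_*=\frac{rs}{2\nu}\big(1-\frac1p\big)\big(1-e^{-\ell_\nu((1))}\big)>0$.
\end{lem}

Lemma \ref{RED} is proved in \S\ref{SECRED}. To produce centered extremals we approach the critical weight from below, as in Hang and Yang's version \cite{HY} of the Frank--Lieb argument. In \S\ref{SECBD} we check the moment condition when $\nu<n$, which includes the Shilov boundary. The main work is the proof of Lemma \ref{MOM} in \S\ref{SECCOMP}--\S\ref{SECMOM}.

\subsection{Final remarks and further problems}

The hypothesis $\nu\ge r(2r+1)$ is used in full only in Lemma \ref{MOM}. By Proposition \ref{LARGE} and \S\ref{COLUMNS}, the weaker hypothesis $\nu\ge2r$ suffices for (\ref{MAIN}) when $p\nu>n+r-1$ and either $p\nu$ is an integer or $(p-1)\nu>r$. The main cases left open are thus those of small weight and small exponent on the domains with $n\le2r^2$.

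We expect (\ref{MAIN}) to hold there as well. The count above suggests that better constants in our estimates would not suffice to prove it. Adding columns without raising the rank is special to rectangular matrices, and we make no claim about the other Cartan domains or about vector-valued representations.

\section{Background on matrix balls}

The formulae of \S\ref{MOB} and \S\ref{POLAR} are classical; see \cite{H,FK}.

\subsection{Automorphisms}\label{MOB}

Let $g_w$ be the involutive automorphism of $D$ which exchanges $0$ and $w$. It extends holomorphically past $\bar D$ and satisfies
\[
h(g_wz,g_wz')=k_w(z)\,h(z,z')\,\overline{k_w(z')},\qquad k_w\cdot(k_w\circ g_w)=1 .
\]
Hence $U_w^\nu f=k_w^\nu\,(f\circ g_w)$ is a unitary involution of $H_\nu$ for each $\nu>r-1$, and $(U^\nu_wf)(0)=\langle f,k_w^\nu\rangle_\nu$. For $\mu=n$ and for $\mu>n+r-1$, the map $g_w$ carries $|k_w|^{2\mu}\sigma_\mu$ to $\sigma_\mu$. So $U_w^\nu$ preserves $J$ when $\mu=p\nu$.

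The {\it barycenter} of a probability measure $\varpi$ on $\bar D$ is $\int z\,d\varpi$.

\begin{lem}\label{CENTER}
(1) If $\varpi$ is a probability measure on $D$, there are points $w\in D$ for which the barycenter of $(g_w)_*\varpi$ is arbitrarily small.

(2) If $\|f\|_\nu=1$ and $\sup_w|(U_w^\nu f)(0)|=1$, then $f$ is a coherent state.
\end{lem}

\begin{proof}
(1) For $\epsilon>0$ consider $\Phi(w)=\int h(g_wz,g_wz)^\epsilon d\varpi(z)$. The integrand lies in $[0,1]$ and is invariant under the diagonal action of the automorphism group on $(z,w)$. It equals $h(z,z)^\epsilon|k_w(z)|^{2\epsilon}$, so it tends to $0$ as $w\to\partial D$. Thus $\Phi$ attains its maximum at some $w_\epsilon$.

Let $\varpi'=(g_{w_\epsilon})_*\varpi$. The function $\Phi$ formed with $\varpi'$ is maximal at $w=0$, and differentiating there gives $\int z\,h(z,z)^\epsilon d\varpi'=0$. Hence
\[
\Big|\int z\,d\varpi'\Big|\le\sqrt r\int\big(1-h(z,z)^\epsilon\big)d\varpi'
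\le\sqrt r\int\big(1-h(z,z)^\epsilon\big)d\varpi,
\]
which tends to $0$ with $\epsilon$.

(2) Testing against polynomials shows that $k_w^\nu\to0$ weakly as $w\to\partial D$. So the supremum is attained, and $|\langle f,k_w^\nu\rangle_\nu|=1$ for some $w$.
\end{proof}

\subsection{Polar coordinates}\label{POLAR}

For real $M,s>r-1$, let $\beta_{M,s}$ be the probability measure on Hermitian $r\times r$ matrices $0<y<1$ with density proportional to $\det(y)^{M-r}\det(1-y)^{s-r}$. It is invariant under unitary conjugation. The eigenvalues $1>y_1>\dots>y_r>0$ have density proportional to
\begin{equation}\label{JACOBI}
V(y)^2\prod_j y_j^{M-r}(1-y_j)^{s-r},\qquad V(y)=\prod_{i<j}(y_i-y_j).
\end{equation}
If $\mu=n+s$, then
\begin{equation}\label{POL}
\int\psi\,d\sigma_\mu=\iint\psi(y^{1/2}\zeta)\,d\sigma_n(\zeta)\,d\beta_{n,s}(y),
\end{equation}
and $\Theta=\tr(1-y)$ in these coordinates.

Let $\chi_\m$ be the Schur polynomial in $r$ variables, and put $\phi_\m(y)=\chi_\m(y)/\chi_\m(1)$. As a $U(r)\times U(n)$ module, $\pcal_\m$ is the tensor product of the two irreducible modules labelled by $\m$. Its Fischer reproducing kernel is a constant multiple of $\chi_\m(zw^*)$, and the constant does not depend on $n$.

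For $y>0$, the operator $(T(y)P)(z)=P(yz)$ on $\pcal_\m$ is positive in the Fischer inner product, and $T(y^t)=T(y)^t$. By Schur's lemma,
\begin{equation}\label{SCHUR}
\int_{U(r)}T(vyv^*)\,dv=\phi_\m(y)\cdot\mathrm{Id}\quad\text{on }\pcal_\m .
\end{equation}

\subsection{Adding columns}\label{COLUMNS}

Let $N\ge n$, and regard a function on $D_{r,n}$ as a function of the first $n$ columns on $D_{r,N}$. This preserves the spaces $\pcal_\m$ and the Fischer norm. Hence it preserves the norm of $H_\nu$ for all $\nu>r-1$.

Suppose that $\mu>n+r-1$, and that $\mu=N$ or $\mu>N+r-1$. The image of the measure $\sigma_\mu$ of $\bar D_{r,N}$ under projection to the first $n$ columns is the measure $\sigma_\mu$ of $D_{r,n}$. Indeed, the two have the same moments $\int P\bar Q$ for holomorphic polynomials $P,Q$. This is the classical relation between Bergman spaces and Hardy spaces in more variables; for the ball see \cite{R}. It shows that {\it neither side of (\ref{MAIN}) changes when columns are added.}

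\section{The functions $\tau_\nu$ and $\ell_\nu$}

We first record how $\tau_\nu$ arises. The integrals below are of Hua--Kadell type \cite{H,Kad}. We include the short proof.

\begin{prop}\label{BETA}
For $M,s>r-1$ with $M+s>r$,
\[
\int\phi_\m\,d\beta_{M,s}=\frac{(M)_\m}{(M+s)_\m},\qquad
\int\Theta\,\phi_\m\,d\beta_{M,s}=s\,\tau_{M+s}(\m)\,\frac{(M)_\m}{(M+s)_\m}.
\]
\end{prop}

\begin{proof}
We have $\chi_\m V=\det(y_j^{m_i+r-i})$ and $V=\pm\det((1-y_j)^k)_{0\le k\le r-1}$. The product $\Theta V$ is given by the latter determinant with the exponent $r-1$ replaced by $r$. By Andr\'eief's identity, the integrals of $\chi_\m$ and $\Theta\chi_\m$ are, up to a common constant, determinants with entries
\[
\int_0^1y^{M+m_i-i}(1-y)^{s-r+k}dy=\frac{\Gamma(x_i-s)}{\Gamma(x_i)}\,e_k(x_i),
\]
where
\[
x_i=M+s+m_i-i+1,\qquad e_k(x)=\frac{\Gamma(s-r+k+1)\,\Gamma(x)}{\Gamma(x-r+k+1)} .
\]
For $k\le r-1$, $e_k$ is a polynomial of degree $r-1-k$. So $\det(e_k(x_i))$ is a constant multiple of $V(x)$, and hence of $\chi_\m(1)$. Dividing by the case $\m=\zero$ gives the first formula.

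The polynomials $e_0,\dots,e_{r-2}$ span the polynomials of degree less than $r$ which vanish at $1$. Also $e_{r-1}=\Gamma(s)$ and $e_r(x)=s\Gamma(s)/x$. At the nodes $x_i$, the function $1/x$ agrees with the polynomial $I(x)=x^{-1}\big(1-\prod_i(1-x/x_i)\big)$, of degree less than $r$. Therefore replacing $e_{r-1}$ by $e_r$ multiplies the determinant by $sI(1)=s\tau_{M+s}(\m)$.
\end{proof}

\begin{prop}\label{PROPTAU}
Let $\nu>r$.
\begin{enumerate}
\item $\tau_\nu(\m)=\sum_jw_j/x_j$, where the $w_j\ge0$ do not depend on $\nu$ and $\sum w_j=r$.
\item $\tau_\nu(\zero)=r/\nu$, and $\tau_\nu$ decreases strictly when a box is added. Moreover,
\[
\ell_\nu(\m)\ \ge\ \frac{\nu-r}r\sum_{\square\in\m}\frac1{(\nu+c(\square))^2}.
\]
\item $\nu\,\ell_\nu(\m)$ is a nondecreasing function of $\nu$.
\item For $f\in H_\nu$, $\ \sum_{i,j}\|z_{ij}f\|_\nu^2=\sum_\m\kappa_\nu(\m)\|f_\m\|_\nu^2$. In particular, multiplication by $z_{ij}$ is bounded on $H_\nu$.
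\end{enumerate}
\end{prop}

\begin{proof}
(1) Expand (\ref{TAU}) in partial fractions in $\nu$. The residues are $w_j=\prod_{i\ne j}\big(1-\frac1{x_i-x_j}\big)$. They are nonnegative because the differences $x_i-x_j$ are nonzero integers. Letting $\nu\to\infty$ gives $\sum w_j=r$.

(2) For $\m=\zero$ the product in (\ref{TAU}) telescopes. Adding a box $\square$ multiplies $1-\tau_\nu$ by $x^2/(x^2-1)$, where $x=\nu+c(\square)>1$. If $\tau$ and $\tau'$ are the old and new values, then
\[
\log\frac\tau{\tau'}\ge\frac{\tau-\tau'}\tau=\frac{1-\tau}{\tau\,(x^2-1)}\ge\frac{\nu-r}{r\,x^2},
\]
because $\tau\le r/\nu$. Now sum over the boxes.

(3) By (1) and Cauchy--Schwarz, $-\partial_\nu\tau_\nu=\sum w_j/x_j^2\ge\tau_\nu^2/r$. Hence
\[
\partial_\nu\ell_\nu\ge-\frac1\nu+\frac{\tau_\nu}r=-\frac{1-e^{-\ell_\nu}}\nu\ge-\frac{\ell_\nu}\nu .
\]

(4) Let $f$ be a polynomial, and suppose first that $\nu>n+r-1$. The left side is then the invariant quadratic form $\int|z|^2|f|^2d\sigma_\nu$. So the $\pcal_\m$ are orthogonal for it, and on each of them it is a multiple of $\|f\|_\nu^2$. Summing over an orthonormal basis of $\pcal_\m$ shows that the multiple is
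\[
\int(r-\Theta)\phi_\m\,d\beta_{n,\nu-n}\Big/\int\phi_\m\,d\beta_{n,\nu-n}=\kappa_\nu(\m).
\]
Both sides of the identity are rational in $\nu$, so it holds for all $\nu>r$. It extends to $H_\nu$ because $\kappa_\nu$ is bounded.
\end{proof}

\section{Centered extremals: Proof of Lemma \ref{RED}}\label{SECRED}

Throughout this section $(n,\mu,p)$ is admissible.

\subsection{A non-sharp inequality}

\begin{prop}\label{BOUNDED}
There is $C$ such that $J(f)\le C\|f\|_\nu^{2p}$ for all polynomials $f$.
\end{prop}

\begin{proof}
Let $k=\lceil p\rceil-1\ge1$, so that $\mu/(k+1)>r$. Aronszajn's theorem on products of kernels \cite{A} gives $\|fg\|_{\alpha+\alpha'}\le\|f\|_\alpha\|g\|_{\alpha'}$. Hence $\|f\|_{L^{2l}(\sigma_\mu)}\le\|f\|_{\mu/l}$ for $l=k,k+1$.

Write $\frac1p=\frac{1-\theta}k+\frac\theta{k+1}$ with $0<\theta\le1$. In a Fischer-orthonormal basis adapted to the $\pcal_\m$, the spaces $H_\alpha$ are weighted $\ell^2$ spaces. Interpolation with change of measure \cite{SW} bounds $\|f\|^2_{L^{2p}(\sigma_\mu)}$ by
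\[
\sum_\m\frac{\|f_\m\|_F^2}{(\mu/k)_\m^{1-\theta}\,(\mu/(k+1))_\m^{\theta}} .
\]
By Stirling's formula, $(\alpha)_\m\asymp\prod_jm_j!\,(1+m_j)^{\alpha-j}$ for each fixed $\alpha>r-1$. So the denominator is comparable to $(\nu)_\m$.
\end{proof}

Thus $H_\nu$ maps continuously into $L^{2p}(\sigma_\mu)$. When $\mu=n$, this defines the boundary values of $f\in H_\nu$. They are compatible with multiplication by $z_{ij}$ and with the operators $U_w^\nu$, since this is so for polynomials.

\subsection{Second variation}

\begin{prop}\label{SECOND}
Let $r<\alpha\le\nu$, and suppose that $f$ maximizes $J$ on the unit sphere of $H_\alpha$. Let $b$ be the barycenter of $|f|^{2p}\sigma_\mu/J(f)$. Then
\begin{equation}\label{HESS}
\frac p{J(f)}\int|z|^2|f|^{2p}d\sigma_\mu\ \le\ \sum_\m\kappa_\alpha(\m)\|f_\m\|_\alpha^2+(p-1)|b|^2 .
\end{equation}
If $\alpha<\nu$, then a maximizer exists, and every maximizer has $b=0$.
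\end{prop}

\begin{proof}
Let $E$ denote expectation with respect to $|f|^{2p}\sigma_\mu/J(f)$. For $t\in\C$, maximality gives
\[
E\,|1+tz_{ij}|^{2p}\le\|(1+tz_{ij})f\|_\alpha^{2p}.
\]
The terms of first order in $t$ show that $b_{ij}=\langle z_{ij}f,f\rangle_\alpha$. The terms of second order, averaged over the argument of $t$, show that
\[
p^2E|z_{ij}|^2\le p\,\|z_{ij}f\|_\alpha^2+p(p-1)|b_{ij}|^2 .
\]
Summing over $i,j$ and using Proposition \ref{PROPTAU}(4) gives (\ref{HESS}).

Now let $\alpha<\nu$. We have $(\alpha)_\m/(\nu)_\m\to0$ as $m_1\to\infty$, so the inclusion $H_\alpha\subset H_\nu$ is compact. By Proposition \ref{BOUNDED}, a maximizer $f$ exists.

For small $w$ we have $k_w^{\alpha-\nu}=1+(\alpha-\nu)\tr(zw^*)+O(|w|^2)$ in the multiplier norm of $H_\alpha$. Since $U_w^\alpha U_w^\nu f=k_w^{\alpha-\nu}f$, the function $U_w^\nu f$ lies in $H_\alpha$. It has the same value of $J$ as $f$. By maximality,
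\[
1\le\|U_w^\nu f\|_\alpha^2=\|k_w^{\alpha-\nu}f\|_\alpha^2
=1+2(\alpha-\nu)\Re\tr(bw^*)+O(|w|^2).
\]
This forces $b=0$.
\end{proof}

\subsection{Completion of the proof}

Assume the moment condition. For $r<\alpha<\nu$ let $f$ be a maximizer as in Proposition \ref{SECOND}, and let $\Lambda_\alpha=J(f)\ge J(1)=1$. The vector $\rho_\m=\|f_\m\|_\alpha^2$ dominates $f$. Comparing (\ref{MC}) with (\ref{HESS}) gives
\[
c\,(1-\rho_\zero)\le\sup_\m|\kappa_\alpha(\m)-\kappa_\nu(\m)| .
\]
By Proposition \ref{PROPTAU}(1), the right side tends to $0$ as $\alpha\uparrow\nu$. Now $|f(0)|\le1$ and $\|f-f(0)\|_\alpha^2=1-\rho_\zero$. So the triangle inequality in $L^{2p}(\sigma_\mu)$ yields
\[
\Lambda_\alpha^{1/2p}\le1+\Lambda_\alpha^{1/2p}(1-\rho_\zero)^{1/2}.
\]
Hence $\Lambda_\alpha\to1$. For a polynomial $P$, let $\alpha\uparrow\nu$ in $J(P)\le\Lambda_\alpha\|P\|_\alpha^{2p}$. This gives $J(P)\le\|P\|_\nu^{2p}$, and the inequality extends to $H_\nu$ by density.

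Suppose now that $\mu>n+r-1$ and $J(f)=\|f\|_\nu=1$. Each $F=U_w^\nu f$ is again a maximizer, and $|F|^{2p}\sigma_\mu=(g_w)_*(|f|^{2p}\sigma_\mu)$. Let $b$ be the barycenter of this measure. From (\ref{MC}) and (\ref{HESS}) with $\alpha=\nu$ we get
\[
c\,(1-|F(0)|^2)\le(p-1)|b|^2 .
\]
By the two parts of Lemma \ref{CENTER}, $f$ is a coherent state. \qed

\section{The Shilov boundary and large exponents}\label{SECBD}

\begin{prop}\label{LARGE}
An admissible triple with $\nu<n$ satisfies the moment condition. In particular, if $n>2r$ and $1<p\le2$, then
\begin{equation}\label{SHILOV}
\int|f|^{2p}d\sigma_n\le\|f\|_{n/p}^{2p}\qquad(f\in H_{n/p}).
\end{equation}
\end{prop}

\begin{proof}
We have $\kappa_\nu=r+(n-\nu)\tau_\nu$ with $n-\nu>0$. By Proposition \ref{PROPTAU}(2), $\kappa_\nu(\zero)=rn/\nu$, and $\kappa_\nu(\m)\le\kappa_\nu((1))<rn/\nu$ for $\m\ne\zero$. It therefore suffices to prove that
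\begin{equation}\label{VAR}
\int|z|^2|f|^{2p}d\sigma_\mu\ \ge\ \frac{rn}\mu\,J(f).
\end{equation}
For $\mu=n$ this is an identity.

Let $\mu=n+s$ with $s>r-1$. Let $A(y_1,\dots,y_r)$ be the average of $|f|^{2p}$ over the $U(r)\times U(n)$ orbit of the diagonal matrix with entries $t_j$, where $|t_j|^2=y_j$. As a function of $t$ it is plurisubharmonic and invariant under the torus. So $A$ is nondecreasing in each $y_j$.

For $\epsilon>0$, the substitution $y_j\mapsto\frac{(1+\epsilon)y_j}{1+\epsilon y_j}$ increases each variable. Including the Jacobian, it multiplies the density (\ref{JACOBI}) of $\beta_{n,s}$ by $(1+\epsilon)^{rn}\prod_j(1+\epsilon y_j)^{-\mu}$. Therefore
\[
\int A\,d\beta_{n,s}\ \ge\ \int A\,(1+\epsilon)^{rn}\prod_j(1+\epsilon y_j)^{-\mu}\,d\beta_{n,s}.
\]
Differentiating at $\epsilon=0$ gives $\int A\,(rn-\mu\tr y)\,d\beta_{n,s}\le0$, which is (\ref{VAR}).

Finally, (\ref{SHILOV}) follows from Lemma \ref{RED} applied to $(n,n,p)$.
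\end{proof}

\section{Comparison of two eigenvalue distributions}\label{SECCOMP}

In \S\ref{SECMOM} we will have to integrate $\phi_\m(y^p)$, which Proposition \ref{BETA} does not cover. We bound the law of $y^p$ by a law which it does cover. From now on, $q=1-1/p$.

\begin{prop}\label{COMP}
Let $1<p\le2$ and $r-1<s\le r$, and put $M=n/p+q(r+1)$. Then
\[
\int\phi_\m(y^p)\,\Theta\,d\beta_{n,s}\ \le\ \frac{rs}{n+s}\cdot\frac{(M)_\m}{(M+s)_\m}\,e^{-\ell_{M+s}(\m)} .
\]
\end{prop}

\begin{proof}
Note that $M>r$. Let $\tilde\beta_{M,s}$ be the probability measure on ordered eigenvalues which is proportional to $\Theta\,\beta_{M,s}$. By Proposition \ref{BETA}, the assertion is that
\begin{equation}\label{DOM}
\int\phi_\m(y^p)\,d\tilde\beta_{n,s}(y)\ \le\ \int\phi_\m(t)\,d\tilde\beta_{M,s}(t).
\end{equation}
Substitute $t_j=y_j^p$ on the right. Since $p(M-r+1)-1-(n-r)=2(p-1)$, the measure $\tilde\beta_{M,s}$ becomes a constant multiple of $R\,\tilde\beta_{n,s}$, where
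\[
R(y)=\prod_jy_j^{2(p-1)}\cdot\prod_jG(y_j)^{s-r}\cdot
\prod_{i<j}\Big(\frac{y_i^p-y_j^p}{y_i-y_j}\Big)^2\cdot B(y),
\]
\[
G(u)=\frac{1-u^p}{1-u},\qquad B(y)=\frac{\sum_j(1-y_j^p)}{\sum_j(1-y_j)} .
\]

\smallskip\noindent{\it Step 1: $R$ is bounded and nondecreasing in each variable on $(0,1)^r$.}
Boundedness is clear, since $G$ and $B$ take values in $[1,p]$. We estimate the contribution of each of the four factors to $y_i\partial_i\log R$.

The first factor contributes $2(p-1)$. The third contributes a nonnegative amount, because the divided differences of the convex function $u^p$ are nondecreasing.

From $G(u)=p\int_0^1(v+(1-v)u)^{p-1}dv$ we get $0\le uG'/G\le p-1$. As $-1<s-r\le0$, the second factor contributes at least $-(p-1)$.

For the last factor, $u^p\le(2-p)u+(p-1)u^2$ gives $1-u^p\ge p(1-u)-(p-1)(1-u)^2$. Hence $0\le p-B\le(p-1)\Theta$, and
\[
\partial_i\log B=\frac{B-py_i^{p-1}}{B\,\Theta}\ \ge\ -\frac{p-B}{B\,\Theta}\ \ge\ -(p-1).
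\]
So this factor also contributes at least $-(p-1)$, and the sum of the four contributions is nonnegative.

\smallskip\noindent{\it Step 2: positive correlation.}
We use the FKG inequality for densities \cite{FKG,KR}. It states that if a probability density $W$ on $\R^r$ satisfies
\begin{equation}\label{MTP}
W(y\vee y')\,W(y\wedge y')\ge W(y)\,W(y'),
\end{equation}
then any two bounded nondecreasing functions have nonnegative covariance with respect to $W$.

The density $W$ of $\tilde\beta_{n,s}$ is positive exactly on $\Omega=\{1>y_1>\dots>y_r>0\}$. This set is convex and closed under $\vee$ and $\wedge$. For $i<j$ we have $0<y_i-y_j<\Theta$ on $\Omega$, so
\[
\partial_i\partial_j\log W=\frac2{(y_i-y_j)^2}-\frac1{\Theta^2}>0 .
\]
For $y,y'\in\Omega$, the parallelogram with vertices $y\wedge y'$, $y$, $y'$, $y\vee y'$ lies in $\Omega$. Its two edge vectors are nonnegative and have disjoint supports. Integrating the mixed derivative of $\log W$ over it gives (\ref{MTP}).

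The Schur polynomial has nonnegative coefficients, so $\phi_\m(y^p)$ is nondecreasing. Its covariance with $R$ is therefore nonnegative, and this is (\ref{DOM}).
\end{proof}

\section{Small exponents: Proof of Lemma \ref{MOM}}\label{SECMOM}

The hypotheses give $\mu-\nu\le s\le r$. Hence $p\le2$ and $n\ge\mu-r>2r^2>2r$, so that (\ref{SHILOV}) applies. Put
\[
\nu'=\frac np=\nu-\frac sp,\qquad \Delta=q(r+1+s),\qquad \lambda=\frac{\mu-\nu}s=\frac{q\mu}s .
\]
Then
\begin{equation}\label{PARAM}
M+s=\nu+\Delta,\qquad \frac\Delta\nu\le\frac qr,\qquad q(2r+1)\le\lambda\le1 .
\end{equation}

\subsection{Reduction to a single partition}

Write $f_\m=\|f_\m\|_F\,P_\m$ with $P_\m\in\pcal_\m$ and $\|P_\m\|_F=1$. For $0<y<1$ let $f_y(\zeta)=f(y^{1/2}\zeta)$, which is holomorphic near $\bar D$. By (\ref{NORM}),
\[
\|f_y\|_{\nu'}^2\le\sum_\m\rho_\m\frac{(\nu)_\m}{(\nu')_\m}\,\langle T(y)P_\m,P_\m\rangle_F .
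\]
We apply (\ref{SHILOV}), and then Jensen's inequality twice, first for the weights $\rho_\m$ and then for the spectral measure of $T(y)$. This gives
\[
\int|f_y|^{2p}d\sigma_n\le\sum_\m\rho_\m\Big(\frac{(\nu)_\m}{(\nu')_\m}\Big)^p\langle T(y^p)P_\m,P_\m\rangle_F .
\]
Integrate against $\Theta\,d\beta_{n,s}$. By (\ref{POL}), (\ref{SCHUR}) and Proposition \ref{COMP},
\begin{equation}\label{STEP1}
p\int\Theta|f|^{2p}d\sigma_\mu\ \le\ \frac{rs}\nu\sum_\m\rho_\m\,Q(\m)\,e^{-\ell_{\nu+\Delta}(\m)},
\end{equation}
where
\[
Q(\m)=\Big(\frac{(\nu)_\m}{(\nu')_\m}\Big)^p\frac{(\nu+\Delta-s)_\m}{(\nu+\Delta)_\m}.
\]

\subsection{The cost of each box}

A box with $x=\nu+c(\square)$ contributes to $\log Q(\m)$ the amount
\begin{align*}
\int_0^s\Big(\frac1{x-t/p}-\frac1{x+\Delta-t}\Big)dt
&=\int_0^s\frac{q\,(r+1+s-t)}{(x-t/p)(x+\Delta-t)}\,dt\\
&\le\ \frac{q\,r(3r+2)}{2(x-r)^2}.
\end{align*}
Since $x\ge\nu-r+1>2r^2$, we have $x-r>x(2r-1)/2r$. Also $2r(3r+2)/(2r-1)^2\le32/9$ for $r\ge2$. So the contribution is at most $\frac{32}9qr^2/x^2$.

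Write $\ell=\ell_\nu(\m)$. By Proposition \ref{PROPTAU}(2) and $\nu-r\ge2r^2$, the sum of $x^{-2}$ over the boxes is at most $\ell/2r$. Thus
\[
\log Q(\m)\le\tfrac{16}9\,qr\,\ell .
\]
By Proposition \ref{PROPTAU}(3) and (\ref{PARAM}),
\[
\ell_{\nu+\Delta}(\m)\ge\frac\nu{\nu+\Delta}\,\ell\ge\Big(1-\frac qr\Big)\ell .
\]
Now $\frac{16}9r+\frac1r\le2r+\frac12$, and $q(2r+\frac12)\le\lambda-\frac q2$. Therefore
\[
Q(\m)\,e^{-\ell_{\nu+\Delta}(\m)}\le e^{-\gamma\ell},\qquad\gamma=1-\lambda+\frac q2\in(0,1).
\]
The concavity bound $t^\gamma\le1-\gamma+\gamma t$, at $t=e^{-\ell}$, then gives
\begin{equation}\label{STEP2}
Q(\m)\,e^{-\ell_{\nu+\Delta}(\m)}\ \le\ \lambda+(1-\lambda)e^{-\ell}-\frac q2\,(1-e^{-\ell}).
\end{equation}

\subsection{Completion of the proof}

We have $s\lambda=(p-1)\nu$ and $s(1-\lambda)=\nu-n$, while $e^{-\ell}=\nu\tau_\nu(\m)/r$. Hence
\[
\frac{rs}\nu\big(\lambda+(1-\lambda)e^{-\ell}\big)=(p-1)r+(\nu-n)\tau_\nu(\m)=pr-\kappa_\nu(\m).
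\]
Finally, $\ell_\nu(\zero)=0$, and $\ell_\nu(\m)\ge\ell_\nu((1))$ for $\m\ne\zero$. Inserting (\ref{STEP2}) in (\ref{STEP1}) proves the lemma. \qed

\section{Proof of Theorem \ref{THEO} and Corollary \ref{ENT}}

\subsection{The contractive inclusion}

Let $\mu=p\nu$, and let $N$ be the integer with $r-1<\mu-N\le r$. Since $\mu>n+r-1$, we have $N\ge n$. The triple $(N,\mu,p)$ is admissible, because $\nu\ge2r$ and $2p>\lceil p\rceil$.

We claim that it satisfies the moment condition. If $\nu<N$, this is Proposition \ref{LARGE}. If $\nu\ge N$ and $J(f)\ge1$, then
\[
\frac p{J(f)}\int|z|^2|f|^{2p}d\sigma_\mu
=pr-\frac p{J(f)}\int\Theta|f|^{2p}d\sigma_\mu
\ge pr-p\int\Theta|f|^{2p}d\sigma_\mu,
\]
and (\ref{MC}) follows from Lemma \ref{MOM} on $D_{r,N}$.

By Lemma \ref{RED}, (\ref{MAIN}) holds on $D_{r,N}$. By \S\ref{COLUMNS}, it holds on $D_{r,n}$.

Coherent states give equality, since $k_w^\nu=U_w^\nu1$. Conversely, suppose that $f\ne0$ gives equality on $D_{r,n}$. Then its extension to $D_{r,N}$ is a multiple of $h(z,w)^{-\nu}$ for some $w\in D_{r,N}$. The extension does not depend on the last $N-n$ columns of $z$. Differentiating at $z=0$ shows that these columns of $w$ vanish. This proves Theorem \ref{THEO}. \qed

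\subsection{The entropy inequality}

Let $\nu$ be as in Corollary \ref{ENT} and $\|f\|_\nu=1$. Write $d\iota=h(z,z)^{-n-r}dz$. Then
\[
J_p(f):=\int|f|^{2p}d\sigma_{p\nu}=c_{p\nu}\int u^p\,d\iota,\qquad J_1(f)=1 .
\]
Since $0\le u\le1$, the quotient $(u-u^p)/(p-1)$ increases to $-u\log u$ as $p\downarrow1$. By monotone convergence and (\ref{SIGMA}),
\begin{equation}\label{DERIV}
\lim_{p\downarrow1}\frac{1-J_p(f)}{p-1}=\scal(f)-\sum_{i,j}\frac\nu{\nu-i-j+1}.
\end{equation}
The left side is nonnegative by Theorem \ref{THEO}, and it is zero for coherent states.

\subsection{The case of equality}

Suppose that (\ref{DERIV}) vanishes, that is, $1-J_p(f)=o(p-1)$. Put $N=\lfloor\nu\rfloor-r+1$, so that $n\le N\le\nu$. For $p>1$ close to $1$ we have $r-1<p\nu-N\le r$. We regard $f$ as a function on $D_{r,N}$, where both Theorem \ref{THEO} and Lemma \ref{MOM} apply.

Let $b_{ij}=\langle z_{ij}f,f\rangle_\nu$. Rotating the added columns shows that $b_{ij}=0$ for $j>n$. The remaining entries form the barycenter of $|f|^2\sigma_\nu$ on $D_{r,n}$.

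Fix a small $t>0$. Apply (\ref{MAIN}) to $(1+te^{i\theta}z_{ij})f$ and average over $\theta$. On the left we use
\[
\frac1{2\pi}\int_0^{2\pi}|1+te^{i\theta}z_{ij}|^{2p}d\theta
=\sum_k\binom pk^2|tz_{ij}|^{2k}\ge1+p^2t^2|z_{ij}|^2 .
\]
On the right we use $(1+X)^p\le1+pX+\binom p2X^2+C(p-1)|X|^3$ for $|X|\le\frac12$. Summing over $i,j$, we obtain
\[
p\int|z|^2|f|^{2p}d\sigma_{p\nu}\le\sum_{i,j}\|z_{ij}f\|_\nu^2+(p-1)\big(|b|^2+Ct\big)+\frac C{t^2}\big(1-J_p(f)\big),
\]
with $C$ independent of $p$ and $t$. On the other hand, Lemma \ref{MOM} with $\rho_\m=\|f_\m\|_\nu^2$ gives
\[
p\int|z|^2|f|^{2p}d\sigma_{p\nu}\ge\sum_{i,j}\|z_{ij}f\|_\nu^2+c_*\big(1-|f(0)|^2\big)-pr\big(1-J_p(f)\big).
\]
As $p\downarrow1$, the ratio $c_*/(p-1)$ tends to a constant $c_0>0$ which depends only on $r$ and $\nu$. Subtract the two inequalities, divide by $p-1$, and let first $p\downarrow1$ and then $t\downarrow0$. We find that
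\[
c_0\big(1-|f(0)|^2\big)\le|b|^2 .
\]
The entropy is invariant under the operators $U_w^\nu$ of $D_{r,n}$. So the same inequality holds for every $U_w^\nu f$, with $b$ the barycenter of $(g_w)_*(|f|^2\sigma_\nu)$. By Lemma \ref{CENTER}, $f$ is a coherent state. This completes the proof of Corollary \ref{ENT}. \qed

\end{document}
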